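\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{remark*}{Remark}
\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}\def\PP{\mathbb{P}}\def\GG{\mathbb{G}}\def\HH{\mathbb{H}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}\def\sC{\mathscr{C}}
\def\Q{\mathsf{Q}}\def\Quot{\mathsf{Quot}}\def\Sub{\mathsf{Sub}}
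\def\into{\hookrightarrow}\def\onto{\twoheadrightarrow}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\udim}{\underline{dim}}

\begin{document}
\title{Nonvanishing of $K$-theoretic Littlewood--Richardson coefficients
and adjoint bundles on quiver Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when a stable Grothendieck polynomial $G_\nu$ occurs in a product
$G_\lambda G_\mu$. The criterion can be tested in strongly polynomial time,
which answers a question of Adve, Robichaux, and Yong. We also show that
saturation fails in the direction those authors left open, so that the answer is
not given by any fixed system of linear inequalities in $\lambda$, $\mu$, $\nu$.
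The main step is to prove that every $K$-theoretic Littlewood--Richardson
coefficient is the number of points in a transverse intersection. A second
ingredient is an integral analogue of Zariski decomposition for dimension
vectors. The point count, the criterion, and the algorithm all extend to adjoint
line bundles on the quiver Grassmannians of general representations of any
acyclic quiver.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The \emph{stable Grothendieck polynomials} $G^{(\beta)}_\lambda$ are the
generating functions for semistandard set-valued tableaux. In the language of Lam
and Pylyavskyy \cite{LamPyl}, they enumerate the set-valued $P$-partitions of
Young diagrams. Lewis and Marberg \cite{LM} obtain them, together with the shifted
versions of Ikeda and Naruse \cite{IN}, from Hopf algebras of labeled posets.
Much of the interest in these power series comes from Buch's theorem \cite{Buch}
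that the nonnegative integers $k^\nu_{\lambda\mu}$ in the expansion
\begin{equation}\label{k-eq}
G^{(\beta)}_\lambda G^{(\beta)}_\mu
=\sum_\nu \beta^{|\nu|-|\lambda|-|\mu|}\,k^\nu_{\lambda\mu}\,G^{(\beta)}_\nu
\end{equation}
are, up to sign, the Schubert structure constants for the $K$-theory of the
Grassmannian. When $|\nu|=|\lambda|+|\mu|$ they are the classical
\emph{Littlewood--Richardson coefficients} $c^\nu_{\lambda\mu}$.

It is well understood which of the classical coefficients are nonzero. By work of
Klyachko \cite{Klyachko} and Knutson and Tao \cite{KT}, the triples with
$c^\nu_{\lambda\mu}\neq0$ are the lattice points of the cone cut out by
\emph{Horn's inequalities}. In particular, they have the \emph{saturation
property}: $c^\nu_{\lambda\mu}\neq0$ if and only if
$c^{N\nu}_{N\lambda,N\mu}\neq0$. It follows that nonvanishing can be decided in
strongly polynomial time \cite{DM,MNS}. This picture extends to equivariant
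cohomology \cite{ARY,AnRiYo}, and Horn's inequalities also govern the triple
coefficients studied in \cite{CFXY}.

For $K$-theory no such description has been available. Buch \cite[\S7]{Buch}
noticed that one direction of saturation fails, since $k^{(2,1)}_{(1),(1)}=1$
while $k^{(4,2)}_{(2),(2)}=0$. Adve, Robichaux, and Yong \cite[\S4]{ARY} asked
whether the vanishing of $k^\nu_{\lambda\mu}$ can nevertheless be decided in
polynomial time, and recorded the other direction of saturation as open. The
tangent space method, which gives a randomized test for Schubert structure
constants in cohomology \cite{PR}, does not apply directly either. It relies on
the constants being numbers of points, whereas $k^\nu_{\lambda\mu}$ is an Euler
characteristic on a variety of dimension $|\nu|-|\lambda|-|\mu|$.

This article resolves both questions. We prove that $k^\nu_{\lambda\mu}\neq0$ if
and only if $c^\rho_{\lambda\mu}\neq0$ for some $\rho\subseteq\nu$ and
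\begin{equation}\label{horn-eq}
\sum_j w_j(\nu_j+j-1)\ \leq\ \sum_j u_j(\lambda_j+j-1)+\sum_j v_j(\mu_j+j-1)
\end{equation}
for all $(u,v,w)$ in a certain polyhedral cone, which itself depends on the three
partitions. We show that this condition can be tested deterministically in
strongly polynomial time, with the parts of the partitions written in binary
(Theorem~\ref{lr-thm}). The dependence of the cone on the partitions cannot be
removed, as we exhibit a triple with $k^\nu_{\lambda\mu}=0$ and
$k^{2\nu}_{2\lambda,2\mu}\neq0$ (Theorem~\ref{sat-thm}). The criterion rests on
the fact that $k^\nu_{\lambda\mu}$ does count the solutions of an enumerative
problem, once an auxiliary linear map is added to the usual Schubert conditions
(Corollary~\ref{count-cor}).

Our proofs use quiver representations, as Derksen and Weyman did for classical
saturation \cite{DW}, and depend throughout on Schofield's theory of general
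representations \cite{Schofield}. The closest antecedent of our point count is
the theorem of Derksen, Schofield, and Weyman \cite{DSW} equating numbers of
subrepresentations with dimensions of spaces of semi-invariants. As in Brion's
proof of positivity in $K$-theory \cite{Brion}, we use Kawamata--Viehweg
vanishing to turn an Euler characteristic into a dimension.

The paper is arranged as follows. Section~\ref{prelim-sect} collects background.
Section~\ref{grass-sect} defines the \emph{adjoint numbers} of an acyclic quiver
and shows that they count points. Section~\ref{nonvan-sect} characterizes the
nonzero adjoint numbers and gives the algorithm. In Section~\ref{lr-sect} we
specialize to star-shaped quivers and obtain the results about
$k^\nu_{\lambda\mu}$.

\section{Preliminaries}\label{prelim-sect}

We work over $\CC$ and write $\NN=\{0,1,2,\dots\}$. A statement holds for a
\emph{general} point of an irreducible variety if it holds on a dense open subset.

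\subsection{Stable Grothendieck polynomials}

A \emph{set-valued tableau} of shape $\lambda$ fills the Young diagram of
$\lambda$ with finite nonempty sets of positive integers, in such a way that
every choice of one element from each box gives a semistandard tableau. One sets
$G^{(\beta)}_\lambda:=\sum_T\beta^{|T|-|\lambda|}x^T$, where $T$ runs over these
fillings, $|T|$ is the total number of entries, and $x^T$ is the product of $x_i$
over all entries $i$.

The \emph{word} of $T$ is obtained by reading the columns from right to left,
each column from top to bottom, and each box in decreasing order. We say that $T$
\emph{leads from $\lambda$ to $\nu$} if, starting from $\lambda$ and adding a box
to row $i$ for each successive letter $i$, one passes only through partitions and
ends at $\nu$.

\begin{theorem}[{\cite[Thm.~5.4]{Buch}}]\label{buch-thm}
The coefficient $k^\nu_{\lambda\mu}$ is the number of set-valued tableaux of
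shape $\mu$ that lead from $\lambda$ to $\nu$.
\end{theorem}

Let $\cS$ be the tautological subbundle on $\Gr(r,\CC^{r+m})$. A partition
$\lambda$ in the $r\times m$ rectangle and a complete flag $F_\bullet$ determine
the \emph{Schubert variety}
\[X_\lambda:=\{S:\dim(S\cap F_{m+j-\lambda_j})\geq j\text{ for }1\leq j\leq r\}.\]
Write $\cO_\lambda$ for the $K$-theory class of its structure sheaf, with
$\cO_\lambda:=0$ if $\lambda$ does not fit in the rectangle. Let
$\nu^\vee:=(m-\nu_r,\dots,m-\nu_1)$.

\begin{theorem}[{\cite[\S8]{Buch}}]\label{kgr-thm}
The map $G^{(-1)}_\lambda\mapsto\cO_\lambda$ is a ring homomorphism. For $\rho$
and $\nu$ in the rectangle one has
$\chi(\cO_\rho\cdot\cO_{\nu^\vee}\cdot[\det\cS])=\delta_{\rho\nu}$.
\end{theorem}

The isomorphism $\Gr(r,\CC^{r+m})\cong\Gr(m,\CC^{r+m})$ shows that
$k^\nu_{\lambda\mu}$ is unchanged when all three partitions are transposed.

\subsection{General representations}

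Fix a finite quiver $\Q$ with vertex set $I$ and no oriented cycles. Sums indexed
by $i\to j$ run over the arrows. Let $e_i\in\ZZ^I$ be the standard basis vectors.
We order $\RR^I$ coordinatewise and write $|a|:=\sum_ia_i$ and
$a\cdot b:=\sum_ia_ib_i$. The \emph{Euler form}
\[\langle a,b\rangle:=\sum_ia_ib_i-\sum_{i\to j}a_ib_j\]
is unimodular on $\ZZ^I$. The representations with \emph{dimension vector}
$a\in\NN^I$ are the points of
$\Rep(a):=\bigoplus_{i\to j}\Hom(\CC^{a_i},\CC^{a_j})$. For representations $A$
and $B$, the spaces $\Hom(A,B)$ and $\Ext(A,B)$ are the kernel and cokernel of
\begin{equation}\label{delta-eq}
\delta_{A,B}:\bigoplus_i\Hom(A_i,B_i)\to\bigoplus_{\gamma:i\to j}\Hom(A_i,B_j),
\qquad \phi\mapsto(B_\gamma\phi_i-\phi_jA_\gamma)_\gamma.
\end{equation}
Thus $\dim\Hom(A,B)-\dim\Ext(A,B)=\langle\udim A,\udim B\rangle$.

Write $\hom(a,b)$ and $\ext(a,b)$ for the minimal dimensions of these two spaces
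over $\Rep(a)\times\Rep(b)$. The minima are attained by general pairs. We write
$x\into a$, or equivalently $a\onto a-x$, if a general representation of
dimension $a$ has a subrepresentation of dimension $x$. In this case every
representation of dimension $a$ has one, since the condition is closed.

\begin{theorem}[{\cite[Thms.~3.3 and 5.4]{Schofield}}]\label{scho-thm}
For $a,b\in\NN^I$, one has $a\into a+b$ if and only if $\ext(a,b)=0$. Moreover,
\[\ext(a,b)=\max_{x\into a}\,(-\langle x,b\rangle)
=\max_{b\onto y}\,(-\langle a,y\rangle).\]
\end{theorem}

Adding $\langle a,b\rangle$ to this formula gives
\begin{equation}\label{hom-eq}
\hom(a,b)=\max_{a\onto y}\,\langle y,b\rangle=\max_{x\into b}\,\langle a,x\rangle.
\end{equation}
Hence $\hom$ and $\ext$ are homogeneous and subadditive in each argument. Also,
$\ext(x,b)\leq\ext(a,b)$ if $x\into a$, and $\hom(y,b)\leq\hom(a,b)$ if $a\onto y$.

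For $u,v\in\NN^I$, let $\cM(u,v)$ be the scheme of triples $(U,V,\phi)$ with
$U\in\Rep(u)$, $V\in\Rep(v)$, and $\delta_{U,V}(\phi)=0$. For $b\in\NN^I$ with
$b\leq u$ and $b\leq v$, let $\cM_b(u,v)$ be the locus where each $\phi_i$ has
rank $b_i$. The dimension count below goes back to \cite[\S5]{Schofield}.

\begin{lemma}\label{strata-lem}
Let $a=u-b$ and $c=v-b$. Then $\cM_b(u,v)$ is smooth and irreducible of dimension
\[\dim\Rep(u)+\dim\Rep(v)+\langle u,v\rangle-\langle a,c\rangle.\]
Every pair of representations of dimensions $a$ and $c$ occurs as
$(\ker\phi,\coker\phi)$. Near any point of $\cM_b(u,v)$ where
$\Hom(\ker\phi,\coker\phi)=0$, the schemes $\cM(u,v)$ and $\cM_b(u,v)$ coincide.
\end{lemma}

\begin{proof}
The tuples $\phi$ of rank $b$ form a smooth irreducible variety $O$ of dimension
$\sum_i(u_iv_i-a_ic_i)$. For $\phi\in O$ and $\gamma:i\to j$, the image of
$(U_\gamma,V_\gamma)\mapsto V_\gamma\phi_i-\phi_jU_\gamma$ consists of the maps
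sending $\ker\phi_i$ into $\im\phi_j$, so has dimension $u_iv_j-a_ic_j$.
Therefore $\cM_b(u,v)$ is a vector bundle over $O$, and its total space has the
stated dimension. The obvious map $A\oplus B\to B\oplus C$ proves the second claim.

A tangent vector $(\dot U,\dot V,\dot\phi)$ to $\cM(u,v)$ satisfies
$\dot V_\gamma\phi_i+V_\gamma\dot\phi_i=\dot\phi_jU_\gamma+\phi_j\dot U_\gamma$.
Hence $\dot\phi$ induces a morphism $\ker\phi\to\coker\phi$. If this morphism is
zero then $\dot\phi$ is tangent to $O$. Under the last hypothesis, $\cM(u,v)$
thus has the same tangent space as its smooth subscheme $\cM_b(u,v)$, and the two
agree locally.
\end{proof}

\subsection{Cones of dimension vectors}

For $s,q\in\NN^I$, let $\Quot(s)$ be the cone in $\RR^I$ spanned by
$\{y:s\onto y\}$ and let $\Sub(q)$ be the cone spanned by $\{x:x\into q\}$. Define
\begin{align*}
\cA(s)&:=\{a\in\RR_{\geq0}^I:\langle a,y\rangle\geq0\text{ for all }y\in\Quot(s)\},\\
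\cB(q)&:=\{c\in\RR_{\geq0}^I:\langle c,x\rangle\leq0\text{ for all }x\in\Sub(q)\}.
\end{align*}
All four cones are rational and polyhedral. The lattice points of $\cA(s)$ are
the dimension vectors with $\ext(a,s)=0$, and those of $\cB(q)$ are the dimension
vectors with $\hom(c,q)=0$.

Call $S\in\Rep(s)$ \emph{typical} if $\udim S'\into s$ for every
subrepresentation $S'\subseteq S$. The typical representations form a dense open
set $\Omega(s)\subseteq\Rep(s)$.

\begin{lemma}\label{cone-lem}
Let $S\in\Omega(s)$.
\begin{enumerate}
\item[(a)] Each quotient of a direct sum of copies of $S$ has its dimension
vector in $\Quot(s)$. Each rational point of $\Quot(s)$ has a positive integer
multiple that arises in this way.
\item[(b)] If $c\in\Quot(s)\cap\NN^I$ and $c\onto y$, then $y\in\Quot(s)$.
\item[(c)] For $n\geq1$ one has $\Quot(ns)=\Quot(s)$ and $\Sub(nq)=\Sub(q)$.
\end{enumerate}
\end{lemma}

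\begin{proof}
A quotient of $S^{\oplus N}$ is filtered by quotients of $S$, and a direct sum of
quotients of $S$ is a quotient of some $S^{\oplus N}$. This gives (a). For (b),
write $nc=\udim E$ as in (a). Since $nc\onto ny$ by Theorem~\ref{scho-thm}, the
representation $E$ has a quotient of dimension $ny$, and (a) applies again. Part
(c) follows from (b) and its analogue for the opposite quiver.
\end{proof}

\begin{lemma}\label{inj-lem}
Suppose $s_i>0$ for all $i\in I$, and let $S\in\Rep(s)$ be arbitrary. The
dimension vector of any injective representation is a sum of dimension vectors of
quotients of $S$. Consequently, if $a\in\RR^I$ has $\langle a,y\rangle\geq0$ for
all $y\in\Quot(s)$, then $a\geq0$ and so $a\in\cA(s)$.
\end{lemma}

\begin{proof}
The indecomposable injective $J_i$ at the vertex $i$ has
$\Hom(S,J_i)\cong S_i^*$. So for any injective $J\neq0$ there is a nonzero map
$S\to J$. Its cokernel is injective, as the category is hereditary, and the first
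claim follows by induction on $\dim J$. Taking $S$ typical gives
$\udim J_i\in\Quot(s)$, and we have $\langle a,\udim J_i\rangle=a_i$.
\end{proof}

\subsection{Semistability}

Fix $a\in\NN^I$. A representation $C$ is \emph{$a$-semistable} if
$\langle a,\udim C\rangle=0$ and $\langle a,\udim C'\rangle\leq0$ for every
subrepresentation $C'$. Equivalently, $\langle a,\cdot\rangle$ vanishes on $C$
and is nonnegative on its quotients. This is an open condition. The
$a$-semistable representations form an abelian subcategory closed under
extensions, so each has a well-defined multiset of composition factors in this
subcategory, its \emph{stable factors}.

Let $\SI(c)_a$ be the space of polynomial semi-invariants of weight
$\langle a,\cdot\rangle$ on $\Rep(c)$.

\begin{theorem}\label{si-thm}
Suppose $a,c\in\NN^I$ and $\langle a,c\rangle=0$.
\begin{enumerate}
\item[(a)] (\cite{DW,SVdB}) The space $\SI(c)_a$ is spanned by the functions
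$C\mapsto\det\delta_{A,C}$ for $A\in\Rep(a)$.
\item[(b)] (\cite{King}) The points of
$\operatorname{Proj}\bigoplus_{l\geq0}\SI(c)_{la}$ correspond to the multisets of
stable factors of the $a$-semistable representations of dimension $c$.
\end{enumerate}
\end{theorem}

\section{Quiver Grassmannians}\label{grass-sect}

In this section we introduce a family of Euler characteristics that will turn out
to include the numbers $k^\nu_{\lambda\mu}$. We show that each of them is the
cardinality of a finite reduced scheme.

\subsection{Adjoint numbers}

Fix $s,q\in\NN^I$ and let $\GG:=\prod_i\Gr(s_i,\CC^{s_i+q_i})$. Write $\cS_i$ and
$\cQ_i$ for the tautological subbundles and quotient bundles, and let
$H_i:=\det\cS_i^*\cong\det\cQ_i$. For a linear form $w:\ZZ^I\to\ZZ$, put
$H^w:=\bigotimes_iH_i^{w(e_i)}$.

Each $M\in\Rep(s+q)$ gives a section of
$\cE:=\bigoplus_{i\to j}\cS_i^*\otimes\cQ_j$, and these sections generate $\cE$.
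The zero scheme of the section is the \emph{quiver Grassmannian} $Z=\Gr_s(M)$ of
$s$-dimensional subrepresentations $S\subseteq M$. Its tangent space at $S$ is
$\Hom(S,M/S)$.

Assume $M$ is general. Then $Z$ is empty if $\ext(s,q)\neq0$, and otherwise is
smooth of pure dimension
\[d:=\langle s,q\rangle.\]
The pairs $(M,S)$ form a vector bundle over $\GG$, which is irreducible. It
follows that $S$ and $M/S$ are general representations at a general point of each
component of $Z$.

\begin{definition}\label{adm-def}
A triple $(s,q,p)$ of vectors in $\NN^I$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] the integer $r:=p\cdot s$ is positive,
\item[(b)] $p_i>0$ whenever $\langle e_i,q\rangle>0$, and
\item[(c)] $q_i=0$ whenever $i$ is a source of $\Q$.
\end{enumerate}
The \emph{adjoint number} of such a triple is
$\chi(s,q,p):=\chi(Z,K_Z\otimes L)$, where $K_Z$ is the canonical bundle and
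$L:=\bigotimes_iH_i^{p_i}$.
\end{definition}

Condition (c) is only a normalization, since adding new sources of dimension zero
does not change $Z$. To interpret (b), note that the socle of a general
$N\in\Rep(q)$ at the vertex $i$ is the kernel of
$N_i\to\bigoplus_{i\to j}N_j$, which vanishes when $\langle e_i,q\rangle\leq0$.
Thus, for general $N$,
\begin{equation}\label{socle-eq}
\text{every nonzero subrepresentation of $N$ is nonzero at some $i$ with $p_i>0$.}
\end{equation}

For the rest of this section, fix an admissible triple. Define
$t,\theta\in\ZZ^I$ by
\begin{equation}\label{t-eq}
\langle t,x\rangle=p\cdot x-\langle x,q\rangle\quad\text{for all }x,
\qquad\text{and}\qquad\theta:=t-s.
\end{equation}
By adjunction, the exponent of $H_i$ in $K_Z=(K_\GG\otimes\det\cE)|_Z$ is
$-\langle e_i,q\rangle-\langle s,e_i\rangle$, so
\begin{equation}\label{adj-eq}
K_Z\otimes L\cong H^{\langle\theta,\cdot\rangle}.
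\end{equation}

\begin{lemma}\label{key-lem}
The vector $t$ lies in $\NN^I$, as does the vector $t'$ defined by
$\langle t',\cdot\rangle=-\langle\cdot,q\rangle$. For every $c\in\NN^I$ one has
$\ext(t,c)\leq\hom(c,q)$, and the inequality is strict unless $\hom(c,q)=0$.
\end{lemma}

\begin{proof}
Choose a general pair $(C,N)\in\Rep(c)\times\Rep(q)$. Every nonzero injective
representation is nonzero at some source, so $N$ has no injective summand. Let
$N'$ be its inverse Auslander--Reiten translate. The Auslander--Reiten formulas
\cite[\S IV.2]{ASS} give isomorphisms
\[\Hom(N',X)\cong\Ext(X,N)^*\qquad\text{and}\qquad\Ext(N',X)\cong\Hom(X,N)^*,\]
natural in $X$. In particular $\udim N'=t'$.

Let $P$ be the projective representation with
$\Hom(P,X)\cong\bigoplus_iX_i^{\oplus p_i}$. Each
$\eta\in\Hom(P,N)^*\cong\Ext(N',P)$ defines an extension
$0\to P\to T\to N'\to0$ with $\udim T=t$. Consider the exact sequence
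\[\Hom(P,C)\xrightarrow{\ \partial\ }\Hom(C,N)^*\to\Ext(T,C)\to0.\]
It shows that $\ext(t,c)\leq\hom(c,q)$. By naturality, $\partial(v)$ is the
functional $f\mapsto\pm\eta(f\circ v)$. If there is a nonzero $f:C\to N$, then
\eqref{socle-eq} applied to its image provides $v:P\to C$ with $f\circ v\neq0$.
We can then choose $\eta$ so that $\partial\neq0$, which makes the inequality
strict.
\end{proof}

\subsection{A Riemann--Roch formula}

The Todd class of $Z$ can be traded for a product of Chern classes. The proof
substitutes $(1+y)^{-1}$ for a torus character, a device also used by Berget,
Eur, Spink, and Tseng \cite{BEST} for permutohedral varieties.

\begin{proposition}\label{rr-prop}
It holds that
$\chi(s,q,p)=\int_Z\prod_ic(\cS_i)^{-\langle t,e_i\rangle}$.
\end{proposition}

\begin{proof}
By Serre duality and the Koszul resolution of $\cO_Z$,
\[(-1)^d\chi(s,q,p)=\chi(Z,L^{-1})
=\sum_l(-1)^l\chi\bigl(\GG,\textstyle\bigwedge^l\cE^*\otimes L^{-1}\bigr).\]
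Let a torus scale the basis vectors of all the spaces $\CC^{s_i+q_i}$ by
independent characters $z_u$. A fixed point of $\GG$ divides the basis at each
vertex into a set $D_i$ of size $s_i$ and its complement $D_i'$. By
$K$-theoretic localization, the right side above is the value at $z=1$ of the
Laurent polynomial
\[\sum_D\
\frac{\prod_{i\to j}\prod_{u\in D_i,\,v\in D_j'}(1-z_u/z_v)}
{\prod_i\prod_{u\in D_i,\,v\in D_i'}(1-z_u/z_v)}
\ \prod_i\prod_{u\in D_i}z_u^{p_i}.\]
Put $z_u=(1+y_u)^{-1}$, so that $1-z_u/z_v=-z_u(y_v-y_u)$. For $u\in D_i$ the
total exponent of $z_u$ is then $p_i-\langle e_i,q\rangle=\langle t,e_i\rangle$,
and the sum becomes
\[(-1)^d\sum_D\
\frac{\prod_{i\to j}\prod_{u\in D_i,\,v\in D_j'}(y_v-y_u)}
{\prod_i\prod_{u\in D_i,\,v\in D_i'}(y_v-y_u)}
\ \prod_i\prod_{u\in D_i}(1+y_u)^{-\langle t,e_i\rangle}.\]
By cohomological localization with weights $y_u$, this power series is $(-1)^d$
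times the equivariant integral of
$c_{\mathrm{top}}(\cE)\prod_ic(\cS_i)^{-\langle t,e_i\rangle}$ over $\GG$. Now
set $y=0$.
\end{proof}

\subsection{Counting morphisms}

The exponents in Proposition~\ref{rr-prop} may have both signs, so the integral
is not visibly nonnegative. It is the expected number of solutions to the
following problem. Let $\HH:=\bigoplus_i\Hom(\CC^{t_i},\CC^{s_i+q_i})$. Choose a
general pair $(T,M)$ in $\cR:=\Rep(t)\times\Rep(s+q)$, and then a general
subspace $\Lambda\subseteq\HH$ of codimension $r-1$. Define
\[Y:=\{(S,[\phi])\in\Gr_s(M)\times\PP(\Lambda):
\phi\text{ is a morphism $T\to M$ with image in $S$}\}.\]

\begin{theorem}\label{count-thm}
The scheme $Y$ is finite and reduced, and $|Y|=\chi(s,q,p)$.
\end{theorem}

\begin{proof}
We may assume $\ext(s,q)=0$. Let $\cU\subseteq\cR\times\GG\times\HH$ be the
scheme of all $(T,M,S,\phi)$ in which $S$ is a subrepresentation of $M$ and
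$\phi:T\to S$ is a morphism. Locally over $\GG$, it is a product of the base with
$\cM(t,s)$ and an affine space. Fix $b\neq0$, let $\cU_b$ be the locus where
$\phi$ has rank $b$, and put $a:=t-b$ and $c:=s-b$. Since
$\langle s,q\rangle+\langle t,s\rangle=r$, Lemma~\ref{strata-lem} shows that
$\cU_b$ is smooth and irreducible with
\begin{equation}\label{dimU-eq}
\dim\cU_b=\dim\cR+r-\langle a,c\rangle.
\end{equation}
Only the strata that dominate $\cR$ can contribute to $Y$. For these we have
$a\into t$, so by Lemma~\ref{key-lem}
\begin{equation}\label{chain-eq}
\ext(a,c)\leq\ext(t,c)\leq\hom(c,q).
\end{equation}

Consider the projection $\cU_b\to\cR\times\HH$ that forgets $S$. Its fiber
through $(T,M,S,\phi)$ is the scheme $\Gr_c(M/\im\phi)$. The kernel of its
differential is therefore $\Hom(S/\im\phi,M/S)$, which has dimension at least
$\hom(c,q)$. By generic smoothness, the image has dimension at most
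$\dim\cU_b-\hom(c,q)$. So for general $(T,M)$, the maps $\phi$ coming from
$\cU_b$ form a cone in $\HH$ of dimension at most
\begin{equation}\label{bound-eq}
r-\langle a,c\rangle-\hom(c,q)=r-\hom(a,c)-\bigl(\hom(c,q)-\ext(a,c)\bigr).
\end{equation}

Call $b$ \emph{good} if $\cU_b$ dominates $\cR$ and $\hom(a,c)=\hom(c,q)=0$.
Suppose $\cU_b$ is dominant but $b$ is not good. By \eqref{chain-eq} and the
strict inequality in Lemma~\ref{key-lem}, the number \eqref{bound-eq} is at most
$r-1$. The projectivized cone then misses $\PP(\Lambda)$.

Suppose $b$ is good. Then $\ext(a,c)=0$ by \eqref{chain-eq}, so
$\dim\cU_b=\dim\cR+r$. By Lemma~\ref{strata-lem}, the condition
$\Hom(\ker\phi,S/\im\phi)=0$ defines a dense open subset
$\cU_b^\circ\subseteq\cU_b$, which is a smooth open subscheme of $\cU$. Its
complement in $\cU_b$ is stable under scaling $\phi$, and has general fiber of
dimension at most $r-1$ over $\cR$. This complement therefore contributes nothing
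to $Y$. The general fiber of $\cU_b^\circ/\CC^*$ over $\cR$ is smooth of
dimension $r-1$. By Bertini's theorem, the preimage of $\PP(\Lambda)$ in this
fiber is finite and reduced. Hence $Y$ is finite and reduced.

It remains to count its points. On $Z$, the maps \eqref{delta-eq} give a morphism
of bundles
\[\cV:=\bigoplus_i\Hom(T_i,\cS_i)\longrightarrow
\cW:=\bigoplus_{i\to j}\Hom(T_i,\cS_j),\]
and $[\cV]-[\cW]=\sum_i\langle t,e_i\rangle[\cS_i]$ has rank $r-d$. The scheme
$Y$ is the zero scheme of a section of
$(\cW\oplus\cO^{r-1})\otimes\cO(1)$ on the bundle $\PP(\cV)$ of lines in $\cV$.
The rank of this vector bundle equals $\dim\PP(\cV)$. So $|Y|$ is the degree of
its top Chern class, which is $\int_Zc(\cW)/c(\cV)$. This equals $\chi(s,q,p)$ by
Proposition~\ref{rr-prop}.
\end{proof}

The proof also constrains the ranks of the solutions. For any $s\in\NN^I$ and
$\theta\in\ZZ^I$, define the rational polyhedron
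\begin{equation}\label{Pi-eq}
\Pi(s,\theta):=\{c\in\Quot(s):\theta+c\in\cA(s)\}.
\end{equation}

\begin{corollary}\label{nec-cor}
If $\chi(s,q,p)\neq0$, then $\Pi(s,\theta)\cap\cB(q)$ contains a vector $c\leq s$.
\end{corollary}

\begin{proof}
Since $Y$ is nonempty, some $b$ is good. Keep the notation $a=t-b$ and $c=s-b$,
so that $a=\theta+c$ and $c\in\cB(q)$. We have $\ext(a,b)=0$ because $a\into t$,
and $\ext(a,c)=\ext(t,c)=0$ by \eqref{chain-eq}. Subadditivity gives
$\ext(a,s)=0$, so $a\in\cA(s)$.

Take a general $C\in\Rep(c)$ and then a general point of $\cU_b$. In the exact
sequence
\[\Hom(\ker\phi,C)\to\Ext(\im\phi,C)\to\Ext(T,C)\]
the outer terms vanish, as $\hom(a,c)=\ext(t,c)=0$. Thus $\ext(b,c)=0$, which
means that $s\onto c$.
\end{proof}

\section{Nonvanishing}\label{nonvan-sect}

The aim of this section is to prove the converse of Corollary~\ref{nec-cor} and
to make it effective. We first show that $\Pi(s,\theta)$ has a distinguished
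lattice point whenever it is nonempty. We then use this point to produce a section
of $K_Z\otimes L$.

\subsection{Least elements}

The following theorem splits $\theta$ as $a^\circ-c^\circ$ with
$\langle a^\circ,c^\circ\rangle=0$ and with $c^\circ$ as small as possible. It is
analogous to the Zariski decomposition of a divisor on a surface, especially in
Bauer's treatment \cite{Bauer}, except that here no denominators appear.

\begin{theorem}\label{least-thm}
Let $s\in\NN^I$ and $\theta\in\ZZ^I$, and assume $\Pi:=\Pi(s,\theta)$ is
nonempty. There is a vector $c^\circ\in\Pi\cap\NN^I$ such that $c^\circ\leq c$
for all $c\in\Pi$. If $q\in\NN^I$ is such that $\Pi$ meets $\cB(q)$, then
$c^\circ\in\cB(q)$.
\end{theorem}

\begin{proof}
Fix $q$ such that $\Pi\cap\cB(q)$ is nonempty; for example, $q=0$ is allowed. Let
$c^\circ$ be a rational point of this polyhedron that minimizes $|c^\circ|$. A
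least element of $\Pi$ is unique, so it is enough to show that $c^\circ$ is
integral and lies below every point of $\Pi$. We may assume $c^\circ\neq0$.

Put $a^\circ:=\theta+c^\circ$ and fix $S\in\Omega(s)$. By Lemma~\ref{cone-lem}
there is an integer $n\geq1$ such that $c:=nc^\circ$ is the dimension vector of a
quotient $C_0$ of a direct sum of copies of $S$. Let $a:=na^\circ\in\NN^I$.

\medskip\noindent
\emph{Step 1: If $l\geq1$, $A\in\Omega(la)$, and $C\in\Omega(lc)$, then
$\Hom(A,C)=0$.}

Suppose a nonzero map has image of dimension $b$. Then $la-b\into la$ and
$lc\onto lc-b$. The first relation gives $\ext(la-b,s)=0$. The second gives
$\hom(lc-b,q)=0$, and also $lc-b\in\Quot(s)$ by Lemma~\ref{cone-lem}(b). Thus
$c^\circ-b/(ln)$ lies in $\Pi\cap\cB(q)$, contradicting minimality.

It follows that $\langle a,c\rangle\leq0$. Since $a\in\cA(s)$ and $c\in\Quot(s)$,
in fact $\langle a,c\rangle=0$. As $\langle a,\cdot\rangle$ is nonnegative on all
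quotients of $C_0$, this representation is $a$-semistable.

\medskip\noindent
\emph{Step 2: All $a$-semistable representations of dimension $c$ have the same
stable factors.}

Fix $l\geq1$. By Step 1, the polynomial $\det\delta_{A,C}$ on
$\Rep(la)\times\Rep(lc)$ has no zeros in $\Omega(la)\times\Omega(lc)$. Each
component of its zero set is therefore pulled back from one of the two factors,
and $\det\delta_{A,C}=f(A)g(C)$ for some polynomials $f$ and $g$. For
$C\in\Rep(c)$ we deduce that
\[(\det\delta_{A,C})^l=\pm f(A)\,g(C^{\oplus l}).\]
The functions $C\mapsto\det\delta_{A,C}$ on $\Rep(c)$ are thus all proportional.
By Theorem~\ref{si-thm}(a), each space $\SI(c)_{la}$ has dimension at most one.
The claim now follows from Theorem~\ref{si-thm}(b).

Let $B_1,\dots,B_h$ be the distinct stable factors. Write $b^j$ for the dimension
vector of $B_j$ and $n_j\geq1$ for its multiplicity, so that $c=\sum_jn_jb^j$.
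Note that $\dim\Hom(B_i,B_j)=\delta_{ij}$.

\medskip\noindent
\emph{Step 3: The vector $c^\circ$ is integral.}

Draw an edge from $i$ to $j$ when $\Ext(B_i,B_j)\neq0$. We claim that this graph
has no directed cycles, including loops. Suppose $\Gamma$ is the vertex set of a
cycle, and let $X$ be a general representation of dimension
$x:=\sum_{j\in\Gamma}b^j$. Then $X$ is typical, and it is $a$-semistable because
$\bigoplus_{j\in\Gamma}B_j$ is. Applying Step 2 to the direct sum of $X$ with the
remaining factors shows that the stable factors of $X$ are the $B_j$ for
$j\in\Gamma$.

If $\Gamma=\{j\}$, then $B_j$ has a dense orbit in $\Rep(b^j)$, so
$\Ext(B_j,B_j)=0$, a contradiction. Otherwise, choose $j\in\Gamma$ such that
$B_j$ embeds in $X$. Then $b^j\into x$, so $\langle b^j,x-b^j\rangle\geq0$ by
Theorem~\ref{scho-thm}. But this number equals
$-\sum_{i\in\Gamma\setminus\{j\}}\dim\Ext(B_j,B_i)$, which is negative. The claim
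follows.

After reordering, the matrix $(\langle b^i,b^j\rangle)$ is unitriangular. Since
$\langle a^\circ,b^j\rangle=0$, we have
\[\sum_i\frac{n_i}{n}\langle b^i,b^j\rangle=\langle c^\circ,b^j\rangle
=-\langle\theta,b^j\rangle\in\ZZ\]
for all $j$. Hence every $n_i/n$ is an integer, and $c^\circ\in\NN^I$.

\medskip\noindent
\emph{Step 4: One has $c^\circ\leq c'$ for all $c'\in\Pi$.}

Let $\sC$ be the category of $a$-semistable representations whose stable factors
are among the $B_j$. It is abelian and closed under extensions. By Step 3 it is
generated by an exceptional sequence, so it is equivalent to the category of
representations of an acyclic quiver \cite[Lem.~5]{CB1}. Let $J_j$ be the
injective hull of $B_j$ in $\sC$. For $X$ in $\sC$, the multiplicity of $B_j$ in
$X$ is
\[\dim\Hom(X,J_j)=\langle\udim X,\udim J_j\rangle.\]
Every $B_j$ occurs in $C_0$. Lemma~\ref{inj-lem}, applied in $\sC$, expresses
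$\udim J_j$ as a sum of dimension vectors of quotients of $C_0$. Thus
$\udim J_j\in\Quot(s)$.

It suffices to treat rational $c'\in\Pi$. Write $n'c'=\udim E$, where $n'\geq1$
and $E$ is a quotient of a direct sum of copies of $S$. We have
\[\langle\theta+c',\udim J_j\rangle\geq0=\langle\theta+c^\circ,\udim J_j\rangle,\]
and therefore
\[\dim\Hom(E,J_j)\geq n'\langle c',\udim J_j\rangle
\geq n'\langle c^\circ,\udim J_j\rangle=n'n_j/n.\]
Let $E'$ be the image of the canonical map
$E\to\bigoplus_jJ_j\otimes\Hom(E,J_j)^*$. As $E'$ is a quotient of $E$, we have
$\langle a,\udim E'\rangle\geq0$. As it is also a subrepresentation of an object
of $\sC$, equality holds and $E'$ belongs to $\sC$. The multiplicity of $B_j$ in
$E'$ is $\dim\Hom(E',J_j)=\dim\Hom(E,J_j)$. We conclude that
\[n'c'\geq\udim E'\geq\sum_j(n'n_j/n)\,b^j=n'c^\circ.\qedhere\]
\end{proof}

\subsection{Determinantal sections}

Return to an admissible triple $(s,q,p)$, with $\theta$ as in \eqref{t-eq}.

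\begin{proposition}\label{suff-prop}
Assume $\ext(s,q)=0$. Suppose $\langle\theta,\cdot\rangle=w'+w''$ for linear
forms $w',w'':\ZZ^I\to\ZZ$ such that $w'\geq0$ on $\Quot(s)$ and $w''\geq0$ on
$\Sub(q)$. Then $\chi(s,q,p)>0$.
\end{proposition}

\begin{proof}
The line bundle $L$ is the pullback of an ample line bundle under the projection
of $Z$ to the factors of $\GG$ with $p_i>0$. At a general point $S$ of any
component, \eqref{socle-eq} shows that the differential of this projection is
injective on $\Hom(S,M/S)$. So $L$ is nef and big on each component. The
Kawamata--Viehweg theorem \cite[Thm.~4.3.1]{Laz} says that the higher cohomology
of $K_Z\otimes L$ then vanishes. By \eqref{adj-eq}, it is enough to show that
$H^{w'}$ and $H^{w''}$ have sections that are nonzero at a general point $S\in Z$.

Let $\Q'$ be the full subquiver on the support of $s$. There is an integer vector
$a$ on $\Q'$ with $\langle a,\cdot\rangle_{\Q'}=w'$ on vectors supported there.
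Lemma~\ref{inj-lem} shows that $a$ is a dimension vector and that $\ext(a,s)=0$
for $\Q'$. Choose a representation $A$ of $\Q'$ of dimension $a$ with
$\Ext(A,S)=0$. The bundle map
\[\delta_{A,\cS}:\bigoplus_i\Hom(A_i,\cS_i)\to\bigoplus_{i\to j}\Hom(A_i,\cS_j)\]
is surjective at $S$. Its source is a subbundle of a trivial bundle, so we can
append constant linear forms to obtain a map between bundles of equal rank that
is invertible at $S$. The determinant of this map is the required section of
$H^{w'}$.

Dualizing identifies $Z$ with $\Gr_q(M^*)$ for the opposite quiver. This
preserves each $H_i$ and turns $\Sub(q)$ into the cone of quotients of $q$. The
same argument therefore applies to $w''$.
\end{proof}

We can now state the main result for general quivers.

\begin{theorem}\label{main-thm}
Let $(s,q,p)$ be admissible. If $\ext(s,q)\neq0$ then $\chi(s,q,p)=0$. If
$\ext(s,q)=0$ then the following are equivalent:
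\begin{enumerate}
\item[(a)] $\chi(s,q,p)\neq0$.
\item[(b)] $\langle s,y\rangle+\langle y,q\rangle\leq p\cdot y$ for all
$y\in\Quot(s)\cap\Sub(q)$.
\item[(c)] $\Pi(s,\theta)$ is nonempty and its least element $c^\circ$ has
$\hom(c^\circ,q)=0$.
\end{enumerate}
When these conditions hold, $c^\circ\leq s$.
\end{theorem}

\begin{proof}
In the first case $Z$ is empty, so assume $\ext(s,q)=0$. By
Corollary~\ref{nec-cor} and Theorem~\ref{least-thm}, condition (a) implies (c)
and the bound $c^\circ\leq s$.

Given (c), the integral forms $w'=\langle\theta+c^\circ,\cdot\rangle$ and
$w''=-\langle c^\circ,\cdot\rangle$ satisfy the hypotheses of
Proposition~\ref{suff-prop}. This gives (a). It also gives (b), which says
exactly that $\langle\theta,\cdot\rangle\geq0$ on $\Quot(s)\cap\Sub(q)$.

Finally assume (b). By Farkas's lemma, $\langle\theta,\cdot\rangle$ is a sum of
two rational forms that are nonnegative on $\Quot(s)$ and $\Sub(q)$,
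respectively. Let $n\geq1$ clear their denominators. The triple $(ns,nq,np)$ is
admissible and has $\ext(ns,nq)=0$. Its vector \eqref{t-eq} is $n\theta$, and it
has the same cones as $(s,q,p)$ by Lemma~\ref{cone-lem}(c).
Proposition~\ref{suff-prop} gives $\chi(ns,nq,np)>0$. By Corollary~\ref{nec-cor},
the set
\[\Pi(ns,n\theta)\cap\cB(nq)=n\cdot\bigl(\Pi(s,\theta)\cap\cB(q)\bigr)\]
is nonempty. Now (c) follows from Theorem~\ref{least-thm}.
\end{proof}

Condition (b) is invariant under scaling the whole triple. This yields the form
of saturation that does survive in $K$-theory.

\begin{corollary}
If $(s,q,p)$ is admissible and $n\geq1$, then $\chi(s,q,p)\neq0$ if and only if
$\chi(ns,nq,np)\neq0$.
\end{corollary}

\subsection{Linear programs}

The definitions of our cones involve exponentially many vectors, but the cones
attached to $s$ are projections of small linear systems. The next lemma combines
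Crawley-Boevey's Chern class calculation \cite{CB2} with the hive model
\cite{KT}. Vergne and Walter \cite{VW} describe quiver moment cones in a similar
way. Let $\|\Q\|$ be the total number of vertices and arrows.

\begin{lemma}\label{lp-lem}
In time polynomial in $\|\Q\|+|s|$, one can write down homogeneous systems of
linear inequalities whose real solution sets project onto $\cA(s)$ and onto
$\Quot(s)$.
\end{lemma}

\begin{proof}
Let $a\in\NN^I$, and form the globally generated bundle $\cE$ on
$\prod_i\Gr(a_i,\CC^{a_i+s_i})$, so that $\cQ_i$ now has rank $s_i$. We have
$\ext(a,s)=0$ if and only if a general section of $\cE$ has a zero, that is, if
and only if $c_{\mathrm{top}}(\cE)\neq0$.

Let $\sigma^i_\pi$ be the Schur polynomial of shape $\pi$ in the Chern roots of
$\cQ_i$. These classes form a basis for the cohomology of the $i$th factor as
$\pi$ ranges over the $s_i\times a_i$ rectangle, and they vanish for other $\pi$.
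The dual Cauchy identity gives
\[c_{\mathrm{top}}(\cS_i^*\otimes\cQ_j)=\sum_\pi\sigma^i_{\bar\pi}\,\sigma^j_\pi,
\qquad\bar\pi:=(a_i-\pi_{s_j},\dots,a_i-\pi_1),\]
where $\pi$ runs over the $s_j\times a_i$ rectangle. There is no cancellation in
the product of these sums. Thus $\ext(a,s)=0$ if and only if one can choose such
a partition $\pi$ for each arrow, and a partition $\rho^i$ in the
$s_i\times a_i$ rectangle for each vertex, with the following property. The Schur
function of $\rho^i$ occurs in the product of the Schur functions of the $\pi$
for arrows entering $i$ and of the $\bar\pi$ for arrows leaving $i$.

All of these partitions have at most $|s|$ parts. Introduce one more partition
for each partial product. Each resulting condition $c^\nu_{\lambda\mu}\neq0$ says
that an integer hive exists \cite{KT}. A hive is a solution to $O(|s|^2)$
inequalities with coefficients in $\{0,\pm1\}$, which are linear and homogeneous
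jointly in $\lambda$, $\mu$, $\nu$ and the hive entries. Together with $a\geq0$,
we obtain a homogeneous system whose integer solutions project onto
$\cA(s)\cap\ZZ^I$. By clearing denominators, its real solutions project onto
$\cA(s)$.

To describe $\Quot(s)$, we may pass to the full subquiver on the support of $s$.
By Lemma~\ref{inj-lem} and duality of cones, $c\in\Quot(s)$ if and only if
$\langle\cdot,c\rangle\geq0$ on $\cA(s)$. Write the system for $\cA(s)$ as
$Fa+F'z\geq0$. By Farkas's lemma, the condition on $c$ is that some row vector
$\xi\geq0$ has $\xi F'=0$ and $\xi F=(\langle e_i,c\rangle)_i$.
\end{proof}

\begin{theorem}\label{alg-thm}
There is a deterministic algorithm that decides whether $\chi(s,q,p)\neq0$ for an
admissible triple. It uses a number of arithmetic operations polynomial in
$\|\Q\|+|s|$, on numbers whose length is polynomial in $\|\Q\|+|s|$ and the
binary lengths of $q$ and $p$.
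\end{theorem}

\begin{proof}
Compute $\theta$ and the vector $t'$ of Lemma~\ref{key-lem} by solving
unitriangular systems. Then carry out three steps.
\begin{enumerate}
\item Test whether $q$ lies in the cone $\cA(s)$ of the opposite quiver, that is,
whether $\ext(s,q)=0$. If not, output ``zero.''
\item Minimize $|c|$ over $\Pi(s,\theta)$. If this polyhedron is empty, output
``zero.'' Otherwise the minimizer is the dimension vector $c^\circ$. If
$c^\circ\not\leq s$, output ``zero.''
\item Output ``nonzero'' if $t'\in\cA(c^\circ)$, and ``zero'' otherwise.
\end{enumerate}
By \eqref{hom-eq}, the last test asks whether $\hom(c^\circ,q)=0$. The answer is
therefore correct by Theorem~\ref{main-thm}.

By Lemma~\ref{lp-lem}, each step is a linear program whose constraint matrix has
size polynomial in $\|\Q\|+|s|$. In the third step this uses $c^\circ\leq s$. The
vectors $q$, $\theta$, and $t'$ appear only on the right hand sides. Tardos's
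algorithm \cite{Tardos} solves such programs in polynomial time, with a number of
arithmetic operations bounded by a polynomial in the size of the matrix alone.
\end{proof}

\section{Littlewood--Richardson coefficients}\label{lr-sect}

It remains to identify the numbers in \eqref{k-eq} as adjoint numbers, and to
translate the preceding results into statements about partitions.

\subsection{Star-shaped quivers}

Choose $r,m\geq1$ such that $\lambda$, $\mu$, $\nu$ fit in the $r\times m$
rectangle. Set $(\lambda^1,\lambda^2,\lambda^3):=(\lambda,\mu,\nu^\vee)$, with
$\lambda^\alpha_{r+1}:=0$. Let $\Q$ have a central vertex $*$ and three arms
\[(\alpha,0)\to(\alpha,1)\to\dots\to(\alpha,r)\to *\qquad(\alpha=1,2,3).\]
Let $p:=e_*$. Let $s$ and $q$ vanish at the sources $(\alpha,0)$, and put
\begin{equation}\label{star-eq}
s_*=r,\quad q_*=m,\quad s_{(\alpha,j)}=j,\quad
q_{(\alpha,j)}=m-\lambda^\alpha_j\qquad(1\leq j\leq r).
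\end{equation}
Since $q$ weakly increases along the arms, $(s,q,p)$ is admissible. One has
$p\cdot s=r$ and
$\langle s,q\rangle=rm-\sum_\alpha|\lambda^\alpha|=|\nu|-|\lambda|-|\mu|$.

\begin{proposition}\label{star-prop}
It holds that $k^\nu_{\lambda\mu}=\chi(s,q,p)$. Moreover, $\ext(s,q)=0$ if and
only if $c^\rho_{\lambda\mu}\neq0$ for some $\rho\subseteq\nu$.
\end{proposition}

\begin{proof}
A general $M\in\Rep(s+q)$ consists of the subspaces
$F^\alpha_{m+j-\lambda^\alpha_j}$ of three general flags in $\CC^{r+m}$. The
equations on the arm $\alpha$ define the smooth variety of chains
$S^\alpha_1\subset\dots\subset S^\alpha_r=S$ with $\dim S_j^\alpha=j$ and
$S^\alpha_j\subseteq F^\alpha_{m+j-\lambda^\alpha_j}$. This is the Kempf--Laksov
resolution of $X_{\lambda^\alpha}$. Schubert varieties have rational
singularities \cite[\S3.4]{BK}, so the Koszul class of this arm pushes forward to
$\cO_{\lambda^\alpha}$ on $\Gr(r,\CC^{r+m})$.

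The class $[\cO_Z]$ is the product of the three Koszul classes. The arms involve
disjoint factors of $\GG$ apart from the central one, so $[\cO_Z]$ pushes forward
to $\cO_\lambda\cO_\mu\cO_{\nu^\vee}$. Theorem~\ref{kgr-thm} now gives
$\chi(Z,L^{-1})=(-1)^dk^\nu_{\lambda\mu}$, and the first claim follows by Serre
duality.

The variety $Z$ is nonempty if and only if three general Schubert varieties of
these shapes meet. By Kleiman's transversality theorem, this happens if and only
if the product of their cohomology classes is nonzero. That is equivalent to the
stated condition on $\rho$.
\end{proof}

Let $y\in\Quot(s)\cap\Sub(q)$. Then $y_{(\alpha,0)}=0$. The map at the arrow
$(\alpha,r)\to*$ is surjective in every quotient of a general representation of
dimension $s$, and injective in every subrepresentation of a general
representation of dimension $q$. Hence $y_{(\alpha,r)}=y_*$. We record $y$ by its
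increments
\[u_j:=y_{(1,j)}-y_{(1,j-1)},\qquad v_j:=y_{(2,j)}-y_{(2,j-1)},\qquad
w_{r+1-j}:=y_{(3,j)}-y_{(3,j-1)}\]
for $1\leq j\leq r$. Let $\mathsf{H}(\lambda,\mu,\nu)\subseteq\RR^{3r}$ be the
polyhedral cone of all triples $(u,v,w)$ obtained in this way.

\begin{theorem}\label{lr-thm}
One has $k^\nu_{\lambda\mu}\neq0$ if and only if
\begin{enumerate}
\item[(a)] $c^\rho_{\lambda\mu}\neq0$ for some partition $\rho\subseteq\nu$, and
\item[(b)] the inequality \eqref{horn-eq} holds for all
$(u,v,w)\in\mathsf{H}(\lambda,\mu,\nu)$.
\end{enumerate}
Given the parts of $\lambda$, $\mu$, $\nu$ in binary, one can decide whether
$k^\nu_{\lambda\mu}\neq0$ in strongly polynomial time.
\end{theorem}

\begin{proof}
For $y$ as above we have $\sum_ju_j=\sum_jv_j=\sum_jw_j=y_*$. Summation by parts
gives
\begin{align*}
\langle y,q\rangle&=\sum_j(w_j\nu_j-u_j\lambda_j-v_j\mu_j),\\
\langle s,y\rangle-y_*&=\sum_j(j-1)(w_j-u_j-v_j).
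\end{align*}
So \eqref{horn-eq} is the inequality in Theorem~\ref{main-thm}(b), and the
criterion follows from Proposition~\ref{star-prop}. We may take $r$ to be the
largest number of parts in the input. Then $\|\Q\|+|s|=O(r^2)$, and the last
claim follows from Theorem~\ref{alg-thm}.
\end{proof}

\begin{remark*}
The proof of Proposition~\ref{star-prop} works with any number of arms. Thus one
can also decide in strongly polynomial time whether $G^{(\beta)}_\nu$ occurs in a
product of arbitrarily many stable Grothendieck polynomials, with the number of
factors part of the input.
\end{remark*}

For the data \eqref{star-eq} one computes $t_*=2m+1$ and
$t_{(\alpha,j)}=m-\lambda^\alpha_{j+1}$. All maps in general representations $T$
and $M$ are injective, so a morphism $T\to M$ is determined by its central
component. Theorem~\ref{count-thm} therefore takes the following concrete form.

\begin{corollary}\label{count-cor}
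For $\alpha=1,2,3$, fix general flags $F^\alpha_\bullet$ in $\CC^{r+m}$ and
$E^\alpha_\bullet$ in $\CC^{2m+1}$. Fix also $r-1$ general linear forms on
$\Hom(\CC^{2m+1},\CC^{r+m})$. Then $k^\nu_{\lambda\mu}$ is the number of ways to
choose
\begin{itemize}
\item an $r$-dimensional subspace $S\subseteq\CC^{r+m}$ with three complete flags
$S^\alpha_\bullet$, such that
$S^\alpha_j\subseteq F^\alpha_{m+j-\lambda^\alpha_j}$ for $1\leq j\leq r$, and
\item a nonzero linear map $\phi:\CC^{2m+1}\to S$, up to scaling, on which the
given linear forms vanish, such that
$\phi\bigl(E^\alpha_{m-\lambda^\alpha_{j+1}}\bigr)\subseteq S^\alpha_j$ for
$0\leq j\leq r$.
\end{itemize}
\end{corollary}

\begin{example}
Take $\lambda=\mu=(1)$, $\nu=(2,1)$, and $r=m=2$. The planes $S\subseteq\CC^4$
that meet each of the three planes $F^\alpha_2$ nontrivially form a conic. The
map $\phi$ factors through $\CC^5/(E^1_1+E^2_1+E^3_1)\cong\CC^2$, so it amounts
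to three vectors $f_\alpha\in F^\alpha_2$ with $f_1+f_2+f_3=0$. These triples
form a two-dimensional space. One linear condition leaves a single triple up to
scaling, and it spans $S$. This recovers $k^{(2,1)}_{(1),(1)}=1$.
\end{example}

\subsection{Failure of saturation}

The cone in Theorem~\ref{lr-thm}(b) varies with the partitions. Our last result
shows that some nonlinearity of this kind is unavoidable. Exponents below
indicate repeated parts.

\begin{theorem}\label{sat-thm}
Let $\lambda=\mu=(3^2,2^2,1^2)$ and $\nu=(4^5,3^2,2^2,1^2)$. Then
\[k^\nu_{\lambda\mu}=0\qquad\text{and}\qquad k^{2\nu}_{2\lambda,2\mu}\neq0.\]
Consequently, for $r\geq11$, the triples of partitions with at most $r$ parts
that have nonzero coefficient are not the lattice points of any convex subset of
$\RR^{3r}$.
\end{theorem}

\begin{proof}
We transpose all partitions and apply Theorem~\ref{buch-thm}. The first
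coefficient counts the set-valued tableaux of shape $(6,4,2)$ that lead from
$(6,4,2)$ to $(11,9,7,5)$. Such a tableau has $20$ entries, all at most $4$. Its
$i$th row uses only the letters $i,\dots,4$, so has at most $4-i$ more entries
than boxes. This allows at most $12+3+2+1=18$ entries, so there are no such
tableaux.

For the second coefficient, consider the following tableau of shape
$(6^2,4^2,2^2)$, in which each string of digits is a set:
\[\begin{array}{cccccc}
1&1&1&1&1&357\\
2&2&2&2&234567&8\\
3&3&3&4567\\
4&4&45678&8\\
5&67\\
68&8
\end{array}\]
Starting from $(6^2,4^2,2^2)$, its word passes only through partitions. The
shapes reached after the successive columns are
\begin{align*}
&(6,6,5,4,3,2,1,1),&&(7,7,6,5,4,3,2,1),&&(8,8,6,6,5,4,3,2),\\
&(9,9,7,7,6,5,4,3),&&(10,10,8,8,6,6,5,4),&&(11,11,9,9,7,7,5,5).
\end{align*}
The last is the transpose of $2\nu$, so $k^{2\nu}_{2\lambda,2\mu}\neq0$. Finally,
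$(\lambda,\mu,\nu)$ is the midpoint of $(2\lambda,2\mu,2\nu)$ and the triple of
empty partitions, whose coefficient is $1$.
\end{proof}

Our arguments do not cover the $K$-theoretic Schur $P$- and $Q$-functions of
\cite{IN,LM}. Their products are governed by orthogonal and Lagrangian
Grassmannians, for which we have no analogue of Theorem~\ref{count-thm}.

\begin{problem}
Find enumerative interpretations and polynomial time nonvanishing tests for the
structure constants of the shifted stable Grothendieck polynomials.
\end{problem}

\end{document}
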